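\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}\def\bP{\mathbb P}
\def\nz{\Z/n}\def\cH{\mathcal H}\def\cO{\mathcal O}\def\cV{\mathcal V}
\def\Spec{\operatorname{Spec}}\def\cor{\operatorname{cor}}
\def\Hom{\operatorname{Hom}}\def\Gal{\operatorname{Gal}}
\def\Nis{\mathrm{Nis}}\def\et{\text{\'et}}\def\nr{\mathrm{nr}}

\begin{document}
\title{Kato conjecture for singular arithmetic schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a smooth variety of dimension $d$ over a finite field, Kato's complex computes the Nisnevich cohomology of a sheaf built from the groups $H^{d+1}(-,\nz(d))$. We prove that this cohomology is $\nz$ in degree $d$ and zero otherwise on every integral scheme of dimension $d$ proper over $\Z$, whatever its singularities and residue characteristics. The only assumption is that $n$ is odd or that the function field has no ordering. We deduce a comparison with \'etale cohomology in weight $d$ for all proper schemes over finite fields.
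\end{abstract}
\maketitle

\section*{Introduction}

Let $K$ be a finitely generated field. Its dimension $d$ is its transcendence degree in positive characteristic, and that degree plus one in characteristic zero. For $n\geq2$ put
\[H(K)=H^{d+1}(K,\nz(d)).\]
Here $\nz(d)=\mu_n^{\otimes d}$ if $n$ is invertible, and $\Z/p^r(d)=W_r\Omega^d_{\log}[-d]$ in characteristic $p$. Throughout we assume:
\begin{itemize}
\item[(R)] $n$ is odd, or $K$ has no ordering.
\end{itemize}

To a scheme $X$ of finite type over $\Z$, Kato \cite{K1} attached a complex with $\bigoplus_{\dim x=a}H(\kappa(x))$ in degree $a$. Let $KH_a(X,\nz)$ be its homology. He conjectured that for connected regular proper $X$ it is $\nz$ for $a=0$ and vanishes otherwise, with a correction at the real places, and he proved this in dimension two.

For smooth projective varieties over a finite field, Colliot-Th\'el\`ene \cite{CT} and Suwa \cite{Sw} treated $a\leq3$. Jannsen and Saito \cite[Theorem 0.3]{JS} treated $a\leq4$, and all $a$ under resolution of singularities. Kerz and Saito \cite{KeS1} treated all $a$ for $n$ invertible on $X$, in the geometric and the arithmetic setting; see also Jannsen \cite{J}.

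Regularity is essential in these statements: a cubic with a split node has $KH_1=\nz$. We show that it can be dropped once the conjecture is expressed through sheaf cohomology.

Let $X$ be integral, separated and of finite type over $\Z$, with function field $K$ of dimension $d\geq1$. Define a Nisnevich sheaf $\cH_X$ as follows. A section over an \'etale $X$-scheme $V$ is a class in $H^{d+1}(V\times_X\Spec K,\nz(d))$ that vanishes on the generic fibre of $\Spec\cO^h_{V,x}$ for every non-generic point $x\in V$. If $X$ is smooth over a finite field, $\cH_X$ is the sheaf associated with $H^{d+1}_\et(-,\nz(d))$; see \S6. Kato's complex is then its Gersten resolution \cite{BO,GS,JSS}, so that
\begin{equation}\label{gersten}
KH_a(X,\nz)=H^{d-a}_\Nis(X,\cH_X).
\end{equation}
Our main result is the following.

\begin{thm}\label{main}
Let $X$ be as above, with arbitrary singularities.
\begin{enumerate}
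\item If $X$ is proper over $\Z$, then
\[H^i_\Nis(X,\cH_X)\simeq\begin{cases}\nz&i=d,\\0&i\neq d.\end{cases}\]
\item If $\pi:X'\to X$ is proper and birational with $X'$ integral, then $R\pi_*\cH_{X'}\simeq\cH_X$.
\end{enumerate}
\end{thm}

By \eqref{gersten}, the special case of (1) in which $X$ is smooth over a finite field gives the conclusion of \cite[Theorem 0.3]{JS} for all degrees and all $n$, without resolution of singularities. Condition (R) is needed, as $X=\Spec\Z$, $n=2$ shows. For regular $X$ flat over $\Z$, our assertion concerns $\cH_X$; we do not prove the analogue of \eqref{gersten} there.

Theorem \ref{main} follows from a statement that involves no model of $K$. In \S1 we define groups $C_j(K,\nz)$ of functions on the Abhyankar valuations of rational rank $j$.

\begin{thm}\label{seq}
There is an exact sequence
\[0\to H(K)\xrightarrow{\ \rho\ }C_d(K,\nz)\to\dots\to C_1(K,\nz)\to C_0(K,\nz)=\nz\to0,\]
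compatible with restriction to finite extensions of $K$.
\end{thm}

For $d=1$ this is the sequence of Brauer, Hasse and Noether.

As an application we remove smoothness from \cite[Theorem 0.5]{JS}. On a singular scheme of characteristic $p$, let $\Z/p^r(d)$ be the syntomic complex of \cite{AMMN}. Let $\epsilon$ be the map from the \'etale site to the Nisnevich site.

\begin{thm}\label{comp}
For every proper scheme $X$ of dimension $d\geq1$ over a finite field,
\[H^i_\Nis(X,\tau_{\leq d}R\epsilon_*\nz(d))\xrightarrow{\ \sim\ }H^i_\et(X,\nz(d))\qquad\text{for all }i\leq2d.\]
\end{thm}

For smooth $X$ of pure dimension $d$, the left side is $\mathrm{CH}^d(X,2d-i;\nz)$.

We now outline the proof. In \S1 we show that the complex of valuations is exact below degree $d$. The map $\rho$ is constructed in \S2, its image is determined in \S3, and its injectivity is proved in \S4. In \S5 we attach to each \'etale $X$-scheme the subcomplex of valuations at infinity. This subcomplex computes the cohomology of $\cH_X$. On a proper scheme only the trivial valuation is at infinity, which gives Theorem \ref{main}.

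Several ideas come from earlier work. Top cohomology is described through dual complexes in \cite{JS,J}, and dual complexes are related to spaces of valuations in \cite{Be,Th}. The use of coinvariants in Proposition \ref{charp} follows the equivariant method of \cite{KeS2}. Lemma \ref{unif} is due to Knaf and Kuhlmann \cite{KK} in equal characteristic. Lemma \ref{char} is a version of the Grunwald--Wang theorem in the manner of \cite{Sa}. Moving the divisor of a function into split points, as in \S3, appears for surfaces in \cite{PS}. The Mayer--Vietoris argument in \S4 is related to patching \cite{HHK}. Nisnevich cohomology of singular arithmetic schemes in top degree underlies the class field theory of \cite{KaS}. We use the Bloch--Kato conjecture, now a theorem \cite{BK,V}.

\section{Fundamental lemma}

Valuations are Krull valuations of any rank. We write $\Gamma_v$, $\kappa(v)$ and $K_v$ for the value group, the residue field and the henselization. Abhyankar's inequality reads $\operatorname{rk}_\Q\Gamma_v+\dim\kappa(v)\leq d$. Let $\cV_j=\cV_j(K)$ be the set of $v$ with $\operatorname{rk}_\Q\Gamma_v=j$ and $\dim\kappa(v)=d-j$. For such $v$, we have $\Gamma_v\simeq\Z^j$ and $\kappa(v)$ is finitely generated.

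\begin{defn}
Let $A$ be a regular local ring, essentially of finite type over $\Z$, with fraction field $K$ and regular parameters $t_1,\dots,t_j$. The \emph{$j$-simplex} $\sigma(A;t)$ is the set of valuations dominating $A$ for which the $v(t_i)$ are linearly independent. Its \emph{faces} are obtained by localizing $A$ at the ideals generated by subsets of the $t_i$.
\end{defn}

Every element of $A$ is a finite sum of units times distinct monomials in $t$ \cite[Proposition 2.1]{CP}. Hence $\sigma(A;t)$ is in bijection with the compact space of total orders on $\Z^j$ for which the basis vectors are positive. Its members lie in $\cV_j$ and have the same residue field as $A$.

A subdivision of the orthant into regular cones partitions $\sigma(A;t)$ into simplices. Their rings are the local rings at the origins of the charts of the toric blow-up. Given a finite set $\Phi\subset K^\times$, the expansions above give a subdivision such that, in each of these rings, every element of $\Phi$ or its inverse is a unit times a monomial. We then say that $\Phi$ is \emph{monomial} on the pieces.

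We use the stability theorem \cite[Theorem 1.1]{Ku}: a finitely generated extension of a defectless valued field is defectless if equality holds in Abhyankar's inequality.

\begin{lem}\label{unif}
Every $v\in\cV_j$ lies in a $j$-simplex.
\end{lem}

\begin{proof}
Let first $j=d$, and let $p$ be the residue characteristic. Choose $s_1,\dots,s_d$ with positive independent values, taking $s_1=p$ in characteristic zero. They generate a subfield $K_0$ with value group $\Gamma_0=\bigoplus\Z v(s_i)$ and residue field $\F_p$. Put $e=[\Gamma_v:\Gamma_0]$ and $f=[\kappa(v):\F_p]$. By stability, $[K_v:(K_0)_v]=ef$.

Fix $t_1,\dots,t_d$ whose values form a basis of $\Gamma_v$. The nonnegative part of $\Gamma_v$ is the filtered union of monoids $P=\bigoplus\mathbb N\,v(y_i)$, where the $y_i$ are Laurent monomials in $t$ whose values form a basis. Suppose that $P$ contains the $v(s_i)$. Take the ring generated by the Laurent monomials in $s$ with values in $P$, and let $C$ be its localization at the centre of $v$. It is log regular, hence normal \cite{K2}, and its maximal ideal is generated by monomials. Let $A$ be the local ring at the centre of $v$ of the normalization of $C$ in $K$.

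As $P$ grows, $C$ and $A$ exhaust the valuation rings of $K_0$ and $K$. So for large $P$, the residue field of $A$ is $\kappa(v)$, the rank of $A^h$ over $C^h$ is $ef$, and every element of value zero in the group generated by $s$ and $t$ is a unit of $A$. Then $y_i^e$ is a unit times a monomial $c_i\in C$. Counting monomials, $C/(c)$ has length at most $[\Gamma_0:e\Gamma_v]=e^{d-1}$. For Hilbert--Samuel multiplicities we obtain
\[fe^d\mu((y),A)=f\mu((c),A)=ef\mu((c),C)\leq fe^d.\]
Thus $\mu((y),A)=1$. As $A$ is normal and excellent, it is regular with parameters $y$ \cite[(40.6)]{Na}.

If $j<d$, compose $v$ with an element of $\cV_{d-j}(\kappa(v))$ to get $v'\in\cV_d$. Choose elements whose values span the kernel of $\Gamma_{v'}\to\Gamma_v$, and a simplex containing $v'$ on which they are monomial. By convexity, $d-j$ of its parameters have values in this kernel. Then $v$ lies in the face defined by the other $j$.
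\end{proof}

Suppose $v\in\sigma(A;t)\cap\sigma(A';t')$. Making $t'$ and generators of a model of $A'$ monomial, we find a toric piece of the first simplex that contains $v$ and lies in the second. So the simplices form a basis of compact open sets for a Hausdorff topology on $\cV_j$.

\begin{lem}\label{compact}
Let $g_1,\dots,g_j\in K^\times$. If $j<d$, let $A_0\subset K$ be a local ring, essentially of finite type, with residue field of dimension $d-j$. The set $S$ of valuations with independent $v(g_i)$, dominating $A_0$ if $j<d$, is a compact open subset of $\cV_j$.
\end{lem}

\begin{proof}
The set $S$ is closed, hence compact, for the constructible topology on the space of all valuations. Each $v\in S$ lies in a simplex $\sigma(A;t)\subset S$ on which $g$ is monomial, with $A$ dominating $A_0$. Write $A=B_{\mathfrak p}$ with $B$ finitely generated and containing a model of $A_0$. Being nonnegative on $B$ and positive on $\mathfrak p$ is a constructible condition. A member of $S$ satisfying it has centre $\mathfrak p$ for reasons of dimension, and it has independent values on $t$. So the simplex is a constructible neighbourhood of $v$ in $S$, and finitely many such simplices cover $S$.
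\end{proof}

An orientation of $v\in\cV_j$ is a generator of $\bigwedge^j\Gamma_v$. For an abelian group $\Lambda$, let $C_j(K,\Lambda)$ be the group of locally constant, compactly supported functions from oriented elements of $\cV_j$ to $\Lambda$ that change sign with the orientation. Its elements, called chains, are the $\Lambda$-linear combinations of simplices, each oriented by its ordered parameters. In particular $C_0=\Lambda$.

For $w\in\cV_{j-1}$ put
\[(\partial c)(w)=\sum_v c(v),\]
where $v\in\cV_j$ runs over the refinements of $w$. Each $v$ is oriented by the positive generator $\gamma$ of $\ker(\Gamma_v\to\Gamma_w)$, followed by the orientation of $w$.

Consider the terms coming from one simplex. If $\gamma$ is not a basis vector, reversing its sign gives a second refinement of $w$ in the simplex, and the two terms cancel. Otherwise $w$ lies in a facet and has just one refinement in the simplex. So $\partial$ sends a simplex to the alternating sum of its facets, and $C_\bullet(K,\Lambda)$ is a complex.

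Let $L/K$ be finite. By Lemma \ref{compact}, the map $\cV_j(L)\to\cV_j(K)$ is proper. Making the parameters of a simplex of $K$ monomial on a simplex of $L$ shows that it is a local homeomorphism, with locally constant ramification index $e$ and residue degree $f$. Define the restriction of a chain by
\[c_L(v')=e(v'/v)f(v'/v)\,c(v),\qquad v=v'|_K.\]
This commutes with $\partial$, by the fundamental equality for divisorial valuations of the residue fields. Summing over the extensions of $v$ defines the push-forward of a chain on $L$.

\begin{thm}\label{FL}
For every $\Lambda$, the complex $C_\bullet(K,\Lambda)$ is exact in degrees $j<d$.
\end{thm}

We need two lemmas. A stratum of a simple normal crossing divisor means an irreducible component of an intersection of its components; the ambient scheme is included. Each stratum defines a simplex at its generic point.

\begin{lem}\label{refine}
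Given finitely many simplices, there is a regular quasi-projective model $U$ of $K$ with a simple normal crossing divisor $D$ such that each given simplex is a union of simplices of strata, and these strata contain strata of dimension zero.
\end{lem}

\begin{proof}
Every simplex is a face of a $d$-simplex, so we may start with $d$-simplices $\sigma(A;t)$. Let $\Pi\subset K^\times$ be a finitely generated group containing all their parameters and generators of models of all the $A$. After subdividing, every element of $\Pi$ is a unit times a Laurent monomial in each $A$. Each $A$ is still a localization of a ring generated by elements of $\Pi$. It defines a regular $d$-dimensional cone in $\Hom(\Pi/(\Pi\cap A^\times),\mathbb R)\subset\Hom(\Pi,\mathbb R)$.

Choose a regular projective fan in which all these cones are unions of cones. Let $Y$ be the closure of $\Spec K$ in the corresponding toric compactification of $\Spec\Z[\Pi]$. For a $d$-dimensional cone $\tau$ of the fan inside the cone of $A$, the chart of $Y$ is the spectrum of the subring of $K$ generated by $\Pi\cap\tau^\vee$. One of its local rings is that of the toric piece of $\sigma(A;t)$ belonging to $\tau$. Take for $U$ a small neighbourhood of these finitely many points, and for $D$ the toric boundary.
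\end{proof}

\begin{lem}\label{irr}
Let $B$ be the semi-local ring of finitely many regular closed points on an integral affine scheme of dimension $e\geq2$ and of finite type over $\Z$. Let $g,h_0$ be nonzero coprime elements of its Jacobson radical. Then $V(h)$ is irreducible for some $h\equiv h_0\pmod g$.
\end{lem}

\begin{proof}
In characteristic zero, add a multiple of $g$ to $h_0$ so that $V(h_0)$ is flat over $\Z$. By prime avoidance, map $P=\Z[t_1,\dots,t_{e-2}]$, or $P=\F_p[t_1,\dots,t_{e-1}]$ in characteristic $p$, to $B$ so that the closed points of $V(h_0)$ are isolated in their fibres over $\Spec P$. For large $m$ the same holds for every $h=h_0-\lambda g^m$. All components of such a $V(h)$ then dominate $\Spec P$.

The fraction field of $B$ is a function field in one variable over that of $P$, and $\varphi=h_0/g^m$ is nonconstant. Apply Hilbert's irreducibility theorem for the ring $P$ \cite[Proposition 13.4.1]{FJ} to the separable part of $\varphi$. It gives $\lambda\in P$ such that $\varphi-\lambda$ has only one zero. Then $V(h)$ has only one component.
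\end{proof}

\begin{proof}[Proof of Theorem \ref{FL}]
By Lemma \ref{refine}, a cycle of degree $j<d$ is a combination of simplices $\sigma_S$ of strata $S$ of positive dimension. Consider only strata that contain a stratum of dimension zero. On each such curve choose a closed point lying on no further component of $D$. Let $R$ be the semi-local ring of these points.

We construct $h\in R$ by induction on the dimension of the strata in $\Spec R$. On the curves, let $h$ be a uniformizer. On a stratum $S$ of larger dimension, the functions already chosen glue along its boundary. Extend them to $S$ with irreducible zero locus, using Lemma \ref{irr}. Then $D+V(h)$ has simple normal crossings on $\Spec R$, and each $S\cap V(h)$ is irreducible.

Let $h*\sigma_S$ be the simplex of $S\cap V(h)$, with $h$ as first parameter. Distinct strata have disjoint simplices, so this operation extends linearly. Irreducibility gives
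\[\partial(h*\sigma_S)=\sigma_S-h*\partial\sigma_S.\]
Hence the given cycle is a boundary.
\end{proof}

\section{Local invariants}

Let $k$ be a finite field with the trivial valuation, or a henselian discretely valued field of characteristic zero with finite residue field. For an extension $L/k$ of finite transcendence degree, define $d$ and $H(L)$ as in the introduction, using the transcendence degree over $k$.

\begin{lem}\label{local}
\begin{enumerate}
\item The group $H(L)$ is generated by the classes $\cor_{L\otimes k'/L}(\chi\cup\{a_1,\dots,a_d\})$, where $k'/k$ is finite unramified and $\chi$ is an unramified character of $k'$.
\item Let $L$ be a henselian valued extension of $k$. Suppose that its value group has rational rank $s$ and that its residue field $\kappa$ has transcendence degree $e$. If $s+e<d$, then $H(L)=0$. If $s+e=d$ and $v(t_1),\dots,v(t_s)$ is a basis of the value group, then lifting and multiplying by $\{t_1,\dots,t_s\}$ gives $H(\kappa)\simeq H(L)$.
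\end{enumerate}
\end{lem}

\begin{proof}
The cohomology of $L\otimes k^\nr$ in weight $d$ vanishes above degree $d$; for the $p$-part in characteristic $p$ see \cite[Lemma 2.1]{Sw}. By Hochschild--Serre and Bloch--Kato, $H(L)$ is the group of Frobenius coinvariants of $K^M_d(L\otimes k^\nr)/n$. This gives (1).

In (2), a principal unit is a norm along any unramified extension of degree $n$. So a symbol containing one vanishes in the coinvariants. Modulo these symbols, Milnor $K$-theory is free over that of the residue field on the products of distinct $\{t_i\}$. A general value group is a union of free groups of rank $s$, so every symbol is a sum of symbols with at least $d-s$ unit entries. Both assertions now follow from $K^M_q(\kappa\overline\F_p)/n=0$ for $q>e$.
\end{proof}

For an oriented $v\in\cV_d(K)$, choose $t_i$ whose values form an oriented basis. Lemma \ref{local} identifies $H(K_v)$ with $\nz$ by sending $\chi\cup\{t_1,\dots,t_d\}$, for unramified $\chi$, to $\chi(\mathrm{Frob}_v)$. For $\alpha\in H(K)$, let $\rho(\alpha)(v)$ be the image of $\alpha$. Restriction to a finite extension multiplies this invariant by $ef$, just as for chains.

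\begin{prop}\label{rho}
The function $\rho(\alpha)$ lies in $C_d(K,\nz)$, and $\partial\rho(\alpha)=0$.
\end{prop}

\begin{proof}
We may assume that $n$ is a power of a prime $\ell$. In positive characteristic, write $\alpha$ as in Lemma \ref{local}(1). In characteristic zero, do so after tensoring with the henselization of $\Q$ at $\ell$. For the other primes use the cyclotomic $\Z_\ell$-extension $\Q_\infty$, which is unramified outside $\ell$. By (R), $K\Q_\infty$ has $\ell$-cohomological dimension at most $d$. So the proof of Lemma \ref{local}(1) gives a single expression valid at all primes $p\neq\ell$.

Only finitely many entries $a_i$ occur, all algebraic over $K$. Let $\Phi$ be the set of nonzero coefficients of their minimal polynomials. By the Newton polygon, the values of the $a_i$ lie in the $\Q$-span of $v(\Phi)$. Hence $\rho(\alpha)$ is supported where $v(\Phi)$ has rank $d$. This set is compact by Lemma \ref{compact}.

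Suppose that $\Phi$ is monomial on a $d$-simplex $\sigma(A;t)$. Then the $a_i$ are units times Laurent monomials in finite \'etale extensions of $A^h$. Units of these rings are norms from unramified extensions. Thus $\alpha=\chi\cup\{t_1,\dots,t_d\}$ over the fraction field of $A^h$, with $\chi$ unramified, and $\rho(\alpha)$ is constant on the simplex.

It suffices to check that $\partial\rho(\alpha)$ vanishes at those $w\in\cV_{d-1}$ that are composites of discrete valuations of rank one, since every simplex contains one. Kato's residue maps \cite[\S1]{K1} send $\alpha$ to a Brauer class of the global field $\kappa(w)$. Up to a common sign, its finite local invariants are the values of $\rho(\alpha)$ at the refinements of $w$. They sum to zero, because $\kappa(w)$ inherits (R).
\end{proof}

We shall also use coefficients $\Q_\ell/\Z_\ell$. By Bloch--Kato, $H(K)$ for $n=\ell^r$ is the $n$-torsion subgroup of $H^{d+1}(K,\Q_\ell/\Z_\ell(d))$.

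\section{Classes with prescribed invariants}

\begin{thm}\label{onto}
Every cycle in $C_d(K,\nz)$ lies in the image of $\rho$.
\end{thm}

We first construct a character, and then a symbol on a regular model.

\begin{lem}\label{char}
Let $R$ be the semi-local ring of finitely many closed points $x$ on an integral affine scheme of finite type over $\F_p$ or $\Z[\sqrt{-1}]$. For $m=\ell^r$ with $r\geq2$, the map $H^1(R,\Z/m)\to\bigoplus_xH^1(\kappa(x),\Z/m)$ is surjective.
\end{lem}

\begin{proof}
In characteristic $\ell$ this is Artin--Schreier--Witt theory. Otherwise we may take $R$ to be a semi-local ring of an affine space over $\mathfrak o$. Here $\mathfrak o=\F_p$ in characteristic $p$; in characteristic zero, $\mathfrak o=\Z$ for odd $\ell$ and $\mathfrak o=\Z[\sqrt{-1}]$ for $\ell=2$.

Let $\zeta$ be a primitive $m$-th root of unity. For a unit $u$ of $R[\zeta,1/\ell]$, let $\chi_u$ be the corestriction of its Kummer character. At points prime to $\ell$, we can prescribe $\chi_u$ by prescribing the residues of $u$, since corestriction is surjective for finite fields.

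On the henselization $R^h$ along $\ell$, Artin--Schreier--Witt theory gives a character $\chi_0$ with the required values. The group $\Delta=\Gal(\mathfrak o[\zeta]/\mathfrak o)$ is cyclic, say generated by $\sigma$. Choose $a\in\Z_\ell^\times$ in the appropriate class modulo $m$, with $a^{|\Delta|}-1$ of valuation exactly $r$. We obtain an exact sequence
\[0\to\Z_\ell(1)[\Delta]\xrightarrow{\sigma-a}\Z_\ell(1)[\Delta]\to\Z/m\to0\]
on $R^h[1/\ell]$. The ring $B=R^h[\zeta,1/\ell]$ has trivial Picard group, so $H^2(B,\Z_\ell(1))$ is torsion free. Hence $\chi_0=\chi_u$ for some $u\in B^\times$.

This $u$ is a power of $1-\zeta$ times a unit of $R^h[\zeta]$. The class of that unit modulo $m$-th powers depends only on its reduction modulo a power of $\ell$. By the Chinese remainder theorem we may therefore take $u\in R[\zeta,1/\ell]^\times$, with the required residues at the other points. Then $\chi_u$ is unramified on $R$, since it agrees with $\chi_0$ on $R^h[1/\ell]$.
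\end{proof}

\begin{prop}\label{symbol}
Let $X$ be regular, integral and projective of dimension $d$ over $\F_p$ or $\Z[\sqrt{-1}]$, and let $m$ be as above. Let $D_1,\dots,D_d$ be regular divisors, possibly disconnected, that meet transversally, and put $\Sigma=\bigcap D_i$. Let $c_x\in\Z/m$, $x\in\Sigma$, have sum zero along every component of every $\bigcap_{k\neq i}D_k$. Then $\sum c_x\sigma_x$ lies in the image of $\rho$, where $\sigma_x$ is the simplex of $D_1,\dots,D_d$ at $x$.
\end{prop}

\begin{proof}
Write $D_J=\bigcap_{j\in J}D_j$. By Lemma \ref{char}, there is a character $\chi$ with $\chi(\mathrm{Frob}_x)=c_x$ that is unramified outside an effective divisor $H$ containing no component of any $D_J$. Call a closed point $x\notin H$ \emph{split} if $\chi(\mathrm{Frob}_x)=0$.

We may enlarge the multiplicities of $H$ so that $\chi\cup\{u\}=0$ over $K_v$ whenever $v$ is centred on $H$ and $u\in1+I_H\cO_v$. Indeed, for some fixed $b$, each local equation $h$ of $H$ satisfies $h^b=\operatorname{Tr}\theta$ with $\theta$ integral in the cyclic cover. Then
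\[N(1+h^b\theta y)=1+h^{2b}(y+a_2y^2+\cdots)\]
with integral $a_i$. By Hensel's lemma, $(2b+1)H$ has the required property.

We construct functions $f_i$ and closed sets $B_i\supset D_i$ in turn. With $Z_i=B_1\cap\dots\cap B_i$ and $Z_0=X$, we require:
\begin{enumerate}
\item[(a)] Near $\Sigma$, we have $B_i=D_i$ and $f_i$ is an equation of $D_i$. Outside $B_i$, $f_i$ is a unit congruent to $1$ modulo $I_H$.
\item[(b)] For $J\subset\{i+1,\dots,d\}$, the sets $Z_i\cap D_J$ and $Z_i\cap D_J\cap H$ have codimension at least $i+|J|$ and $i+|J|+1$ respectively.
\item[(c)] Every point of $Z_i\cap D_{i+1}\cap\dots\cap D_d$ outside $\Sigma$ is split.
\end{enumerate}

Suppose that stage $i<d$ is reached. Put $D=D_{i+1}$, and let $T=Z_i\cap D_{i+2}\cap\dots\cap D_d$ with its reduced structure. Then $\dim T\leq1$, and $T\cap D$ and $T\cap H$ are finite and disjoint. For $J\subset\{i+2,\dots,d\}$, no component attaining a bound in (b) lies in $D$. Choose a finite set $\Xi$ of closed points outside $D$ that meets each such component.

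\emph{Claim.} There is a finite set $S$ of split regular points of $T$, outside $D\cup H\cup\Xi$ and meeting every curve of $T$, such that the line bundle $I_D|_{T-S}$ has a generator $g$ equal to $1$ on the scheme $T\cap H$.

Choose local generators at the singular points of $T$ and at its points on $D\cup H\cup\Xi$, taking $1$ outside $D$. On each curve $C$ of $T$ they define an idele. By (c), the value of $\chi|_C$ on this idele is $\sum_{x\in\Sigma\cap C}c_x$. This is zero, because by (a) a curve of $T$ through $\Sigma$ is a component of $\bigcap_{k\neq i+1}D_k$. By class field theory and Chebotarev's theorem, the kernel of $\chi|_C$ in a ray class group is generated by split primes. So some function on $C$ approximates the local generators as closely as we wish and has all its other zeros and poles at split points. For close enough approximations, these functions glue to $g$. This proves the claim.

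Let $\mathcal L$ be ample. A power of $\mathcal L|_T$ has a section with zero set $S$. To see this, choose an effective divisor with support $S$ having the same degrees as a power of $\mathcal L$ on the curves of positive characteristic. The difference is torsion in $\operatorname{Pic}T$, by the finiteness of class groups. Extend a power of the section to $X$ so that it vanishes on $H\cap D$ and not at $\Xi$. Its nonvanishing locus $W$ is affine.

We can now choose $f_{i+1}\in\Gamma(W,I_D)$ that equals $g$ on $T\cap W$, equals $1$ on $H\cap W$, and is a unit at $\Xi$. Let $B_{i+1}$ be the union of $D$, of $X-W$, and of the locus where $f_{i+1}$ does not generate $I_D$. It misses $\Xi$ and meets $T$ in $(T\cap D)\cup S$. So (a)--(c) hold at stage $i+1$.

Put $\alpha=\chi\cup\{f_1,\dots,f_d\}$, and let $v\in\cV_d$ have centre $x$. If $x\in\Sigma$, then $\rho(\alpha)(v)$ has the required value by (a). If $x$ is split, $\chi$ vanishes on $K_v$. Otherwise $x\notin B_i$ for some $i$. Then $\chi\cup\{f_i\}$ vanishes on $K_v$: by the choice of $H$ if $x\in H$, and because $\chi$ is unramified and $f_i$ is a unit if $x\notin H$.
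\end{proof}

\begin{proof}[Proof of Theorem \ref{onto}]
We may use coefficients $\Lambda=\Q_\ell/\Z_\ell$. By Theorem \ref{FL} over $\Z$, a $d$-cycle $\tau$ is a $\Lambda$-linear combination of integral cycles. Choose a finite set $\Phi\subset K^\times$ whose values have rank $d$ throughout their supports.

By de Jong \cite[Theorems 4.1 and 8.2]{dJ1}, some finite extension $L/K$ has a regular projective model on which $\Phi$ consists of units outside a simple normal crossing divisor. In characteristic zero we take $\sqrt{-1}\in L$. After barycentric subdivision, the divisor has the form $D_1+\dots+D_d$ of Proposition \ref{symbol}.

Write $\tau=[L:K]\tau'$, using the same integral cycles. Then $\tau'_L$ is supported on the simplices $\sigma_x$. Its boundary vanishes on their interior walls, so it is constant on each of them. Its boundary also vanishes on their facets, which gives the hypothesis of Proposition \ref{symbol}. Hence $\tau'_L=\rho(\alpha)$ for some class $\alpha$ on $L$. Computing over each $K_v$ gives $\rho(\cor\alpha)=[L:K]\tau'=\tau$.
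\end{proof}

\section{Hasse principle for valuations}

\begin{thm}\label{inj}
The map $\rho$ is injective.
\end{thm}

We treat positive characteristic first, then $p$-adic function fields, and finally characteristic zero.

\begin{prop}\label{charp}
Theorem \ref{inj} holds if $K$ has characteristic $p>0$.
\end{prop}

\begin{proof}
Let $\Lambda=\Q_\ell/\Z_\ell$, allowing $\ell=p$. For a smooth affine variety $V$ of dimension $e$, put $h(V)=H^{e+1}(V,\Lambda(e))$. We use three consequences of duality, purity and affine vanishing; see \cite[\S2]{JS} and \cite{JSS}. The group $h(V)$ is divisible. It is dual to the Frobenius invariants of the torsion-free group $H^e_c(\overline V,\Z_\ell)$. For a smooth divisor $Z\subset V$, the sequence
\begin{equation}\label{gysin}
h(V)\to h(V-Z)\to h(Z)\to0
\end{equation}
is exact.

Suppose $\rho(\alpha)=0$, and represent $\alpha$ on a smooth affine model $U_0$. By \cite[Theorem 5.13]{dJ2}, a projective compactification of $U_0$ has a smooth projective Galois alteration $X$, with group $G$ and function field $L$. Thus $L^G/K$ is purely inseparable. The preimage of the boundary lies in a simple normal crossing divisor $D=\sum D_i$ whose $D_i$ are smooth and $G$-stable, possibly disconnected.

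\emph{Step 1.} There is a $G$-stable ample divisor $H$, containing no stratum, such that $h(S-H)=0$ for every stratum $S$ of dimension $e\geq2$. This divisor may be singular.

Embed $X/G$ in a projective space, and let $H$ be the preimage of a general hyperplane. To find one, we may extend the constants by a large prime degree different from $\ell$. The universal hyperplane section of $S$ has smooth total space. For $\ell\neq p$, the direct image of $\Q_\ell$ on the dual projective space is therefore pure \cite{D}. Where its cohomology sheaves are lisse, $H^{e-1}(\overline{S\cap H},\Q_\ell)$ is pure of weight $e-1>0$.

The multiplicity of the Frobenius eigenvalue $1$ on this group is the same for all $\ell$, including $p$. Indeed, in the spectral sequence of a smooth projective hypercovering, only the row $H^0$ contributes to it. For $\ell=p$ this uses \cite{KM} and the fact that \'etale cohomology is the slope zero part of crystalline cohomology. The eigenvalue $1$ does not occur on $H^e(\overline S,\Q_\ell)$ either. So it does not occur on $H^e_c(\overline{S-H},\Q_\ell)$, and $h(S-H)=0$.

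\emph{Step 2.} Put $U=X-D-H$. Let $Q$ be the set of one-dimensional strata of $D$. Let $P$ consist of the zero-dimensional strata and the points where $H$ meets a curve of $Q$. Iterated residues, taken in the order of the $D_i$, and signed incidence give a $G$-equivariant complex
\begin{equation}\label{PQ}
0\to h(U)\to\Lambda^P\to\Lambda^Q\to0.
\end{equation}
We claim that it is exact. The last map is onto because $H$ meets every curve. For the rest, use induction on the dimension and on the number of $D_i$. For curves the claim is the Brauer--Hasse--Noether theorem. In larger dimension with $D=\emptyset$, it is Step 1. In general write $D=D'+Z$. The kernels of $\Lambda^P\to\Lambda^Q$ for $(X,D')$, $(X,D)$ and $(Z,D'\cap Z)$ form a short exact sequence. Comparing it with \eqref{gysin} proves the claim.

\emph{Step 3.} Since $h(U_0)$ is divisible, $\alpha=\cor_{L/K}\beta$ with $\beta\in h(U)$. Each point of $P$ determines a flag of strata, and hence a valuation in $\cV_d(L)$. This assignment is injective and equivariant. The extensions to $L$ of a valuation of $K$ form one $G$-orbit. As residues commute with corestriction, $\rho(\alpha)=0$ implies that $\beta$ maps to zero in $(\Lambda^P)_G$.

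Now $H_1(G,\Lambda^Q)=0$, because $G'^{\rm ab}\otimes\Lambda=0$ for every finite group $G'$. By \eqref{PQ}, $\beta$ vanishes in $h(U)_G$. Corestriction factors through this group, so $\alpha=0$.
\end{proof}

Together with Lemma \ref{local}(2), this has the following consequence.
\begin{itemize}
\item[($*$)] Let $L$ be a henselization of a finitely generated extension of a $p$-adic field, at a valuation extending the $p$-adic one. A class in $H(L)$ is zero if it vanishes at all refinements of that valuation with finite residue field.
\end{itemize}

\begin{prop}\label{wild}
Let $k/\Q_p$ be finite, let $F/k$ be finitely generated of transcendence degree $r$, and let $M$ be a discrete Galois module over $F$ killed by a power $n$ of $p$. If $\alpha\in H^{r+2}(F,M)$ vanishes on $F_v$ for every valuation $v$ extending that of $k$, then $\alpha=0$.
\end{prop}

The induction rests on a lemma about curves. Let $(E,w)$ be a henselization of a finitely generated extension of $k$, at a valuation for which Abhyankar's inequality over $k$ is an equality. Extend $w$ to $E(z)$ with transcendental residue field extension, and compose with a place of the new residue field over $\kappa(w)$. We call the result a \emph{branch valuation}.

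\begin{lem}\label{branch}
Let $U\subset\bP^1_E$ be dense and open. Let $M'$ be a sheaf of $\nz$-modules on $U$, with $n$ a power of $p$, that becomes constant on $U'\times_EE^\nr$ for some finite \'etale cover $U'$. If $\xi\in H^1(U,M')$ vanishes at all closed points, then it vanishes on $E(z)_v$ for every branch valuation $v$.
\end{lem}

\begin{proof}
Choose a function whose residue has a zero at the given place, and apply Shapiro's lemma along it. We may then assume that $v(z)$ is positive and smaller than all positive elements of $\Gamma_w$. So $\Gamma_v=\Gamma_w\oplus\Z v(z)$ and $\kappa(v)=\kappa(w)$.

Put $F=E(z)$. Choose $F_1/F$ finite Galois such that $M'$ and $\xi$ become trivial over $F_1E^\nr$. We may make extensions of degree prime to $p$, adjoining $\zeta_p$ and roots of $z$ and of elements of $E$. So we may assume that the inertia group $I$ of $v$ in $F_1E^\nr/F$ is a $p$-group. The decomposition field $F'\subset F_v$ is finite over $F$, and $I=\Gal(F_1E^\nr/F'E^\nr)$.

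It suffices to find a point of the curve of $F'$, in the \'etale locus over $U$, whose decomposition group is all of $\Gal(F_1E^\nr/F')$. We seek one with values in a totally ramified extension $E_m/E$. The maximal subgroups of $I$ correspond to finitely many Kummer extensions $F'E^\nr(f^{1/p})$. We must arrange that no $f$ becomes a $p$-th power in $E_mE^\nr$.

By stability, $F_vE^\nr$ is defectless. So $f^{1/p}$ has a best approximation in this field, and the leading form of the error does not lie in its associated graded ring. Put $\lambda=\zeta_p-1$. After multiplying $f$ by a $p$-th power, it follows that
\begin{equation}\label{normal}
f=a,\qquad\text{or}\qquad f=1+a\ \text{ with }\ 0<v(a)<pv(\lambda),
\end{equation}
where the leading form of $a$ is not a $p$-th power. Conversely, in any valued field of residue characteristic $p$, an element of this shape is not a $p$-th power.

Choose $c\in E$ whose value is positive, primitive, and in the smallest nonzero convex subgroup of $\Gamma_w$. For $m$ prime to $p$, let $E_m=E(\pi)$ with $\pi^m=c$. In a nonprincipal ultraproduct of the $E_m$, the value of $\pi$ is infinitesimal. Hence
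\[z\longmapsto\pi^{p^2}(1+\pi)\]
embeds $F_v$ in this ultraproduct as a valued field. It also embeds $F_vE^\nr$ in the ultraproduct $\widetilde E$ of the $E_mE^\nr$. The embedding of $F'$ gives an $E_m$-point for almost all $m$. By \L o\'s's theorem, it remains to show that $f$ is not a $p$-th power in $\widetilde E$. Note that $v(\pi)$ is not divisible by $p$ there.

Write $a=bz^q(1+O(z))$ with $b\in E^\nr$. If the leading form of $b$ is not a $p$-th power, it stays so in extensions of degree prime to $p$, and we are done. Otherwise $p\nmid q$, and in $\widetilde E$ we have
\[a=y^p(1+q\pi+O(\pi^2)).\]
In the first case of \eqref{normal}, $f/y^p=1+a'$ with $v(a')=v(\pi)$. In the second case $v(a)\leq pv(\lambda)-v(z)$, so $v(y^p\pi)$ is smaller than both $v(py)$ and $pv(\lambda)$. Then $f/(1+y)^p=1+a'$ with $v(a')=v(y^p\pi)$. In both cases $0<v(a')<pv(\lambda)$ and $v(a')$ is not divisible by $p$. So $f$ is not a $p$-th power.
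\end{proof}

\begin{proof}[Proof of Proposition \ref{wild}]
We use induction on $r$; the case $r=0$ is trivial. By Shapiro's lemma we may assume $F=E_0(z)$. Then
\[H^{r+2}(F,M)=H^{r+1}(E_0,N),\qquad N=H^1(\overline E_0(z),M).\]
By induction, it suffices to show that $\alpha$ vanishes in $H^{r+1}(E,N)$ for each henselization $(E,w)$ of $E_0$ over $k$. If Abhyankar's inequality is strict, Lemma \ref{local} gives $\operatorname{cd}_pE\leq r$. So we may take $E$ as in Lemma \ref{branch}.

Vanishing over a henselization is an open condition in the constructible topology on the extensions of $w$ to $E(z)$. By compactness, we may assume that $M$ is finite. We may then represent $\alpha$ in $H^{r+2}(U,M)$ for an affine open $U\subset\bP^1_E$ on which $M$ is locally constant.

\emph{Step 1.} Let $I$ be the inertia group of $E$, and put $N'=(N(-r))_I(r)$. We claim that $H^{r+1}(E,N)\to H^{r+1}(E,N')$ is bijective.

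Both sides are right exact in $N$ and commute with direct sums. So we may suppose that $N(-r)$ is the permutation module of a finite extension $L/E$. The map is then the corestriction $H(L)\to H(L_0)$, where $L_0$ is the maximal unramified subextension. Corestriction is onto in top degree. A refinement of the valuation of $L_0$ has only one extension to $L$. At a refinement with finite residue field, the two local groups are both zero or both of order $n$, so the local corestriction is bijective. Injectivity now follows from ($*$).

\emph{Step 2.} Put $M'=\Hom(M,N'(1))$. For each dense open $V\subset U$, Poincar\'e duality gives
\[H^1_c(V,M')=\Hom_{\Gal(\overline E/E)}(H^1(\overline V,M),N').\]
The projection $N\to N'$ thus defines compatible classes $\xi_V$. Up to sign, the trace of $\alpha\cup\xi_U$ is the image of $\alpha$ in $H^{r+1}(E,N')$. Since $\xi_U$ comes from every $V$, it vanishes at all closed points of $U$. By Lemma \ref{branch}, it vanishes at all branch valuations.

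\emph{Step 3.} It remains to prove that $\alpha\cup\xi_U=0$. Let $\mathcal P$ run over the flat projective models of $\bP^1_E$ over the valuation ring of $E$, and let $Y$ be the special fibre. By proper base change, the cohomology of $U$, with or without compact support, is the hypercohomology of a complex on $Y_\Nis$. Its stalks are computed on the generic fibres of the henselizations of $\mathcal P$.

The inverse limit of the $Y$ is the space of extensions $v$ of $w$. The limit stalk containing the germ of $\alpha$ at $v$ is either $H^{r+2}(E(z)_v,M)$, or the $H^{r+2}$ of a henselian discrete valuation ring with residue field finite over $E$. The germ vanishes in the first case by hypothesis, and in the second because $\operatorname{cd}_pE\leq r+1$. By compactness, all germs of $\alpha$ vanish on some $Y$.

Thus $\alpha$ vanishes on a dense open subset of the curve $Y$, and on the henselizations at the remaining points. By Mayer--Vietoris, $\alpha=\sum\partial\gamma_b$. Here $b$ runs over the branches of $Y$ at those points, and $\gamma_b$ is a class on the generic fibre $R_b$ of the henselization of $\mathcal P$ at $b$. Hence
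\[\alpha\cup\xi_U=\sum\partial(\gamma_b\cup\xi_U|_{R_b}).\]
This formula pulls back to larger models. In the limit, $R_b$ becomes a finite product of fields $E(z)_v$ with $v$ a branch valuation. So $\xi_U|_{R_b}$ vanishes on some model, and the product is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inj}]
By Proposition \ref{charp}, we may assume that $K$ has characteristic zero and that $n$ is a power of a prime $\ell$. We use induction on $d$. Let $\rho(\alpha)=0$. After an extension of degree prime to $\ell$, Gabber's theorem \cite[Theorem 2.4]{IT} gives a regular model $X$ that is projective and flat over $\cO_k[1/\ell]$, for a number field $k$.

The top degree of \cite[Theorem 0.5]{KeS1} says that $\alpha=0$ provided that its residues on $X$ vanish and that it vanishes on $K\otimes_kk_{\mathfrak p}$ for all $\mathfrak p\mid\ell\infty$. The residues lie in the kernels of $\rho$ for the residue fields, which inherit (R). So they vanish by induction. At the infinite places, the relevant group is zero by (R).

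For $\mathfrak p\mid\ell$ we apply Proposition \ref{wild} to each factor of $K\otimes_kk_{\mathfrak p}$. By ($*$), it suffices to check valuations with finite residue field. The restriction $v$ of such a valuation to $K$ also has finite residue field. Either $v\in\cV_d$, or $H(K_v)=0$ by Lemma \ref{local}. In both cases $\alpha$ vanishes on $K_v$.
\end{proof}

\section{Proof of the main theorems}

Theorem \ref{seq} is the conjunction of Proposition \ref{rho} and Theorems \ref{FL}, \ref{onto} and \ref{inj}. We now deduce Theorem \ref{main}.

Let $\mathcal F$ be a Nisnevich sheaf on $X$ whose stalks at non-generic points vanish. It embeds in the direct image of its restriction to $\Spec K$. As one sees on stalks, its image consists of the sections with zero non-generic germs. So $\mathcal F\simeq\cH_X$ as soon as its restriction to $\Spec K$ is $L\mapsto H(L)$. Direct image under a finite morphism is exact in the Nisnevich topology, so this remark lets us assume that $X$ and $X'$ are normal.

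For a nontrivial valuation $v$, let $v^1$ be its coarsening of rank one. Let $V$ be connected, separated and \'etale over $X$, with function field $L$. Say that a valuation $v$ of $L$ is \emph{at infinity} for $V$ if it is trivial or if $v^1$ has no centre on $V$. Let
\[G_\bullet(V)\subset C_\bullet(L,\nz)\]
consist of the chains supported at infinity, and extend the definition additively to disconnected $V$. A nontrivial valuation and its refinements have the same $v^1$, so $G_\bullet(V)$ is a subcomplex. Restriction of chains makes $G_\bullet$ a presheaf.

\begin{lem}\label{excision}
Let $V'\to V$ be \'etale and an isomorphism over a closed subset $Z$, with preimage $Z'$. Then
\[G_\bullet(V-Z)/G_\bullet(V)\xrightarrow{\ \sim\ }G_\bullet(V'-Z')/G_\bullet(V').\]
\end{lem}

\begin{proof}
We may assume that $Z$ is nowhere dense. Both sides vanish in degree zero. In degree $j\geq1$, let $\Omega$ be the set of $v\in\cV_j$ with $v^1$ centred on $Z$, and define $\Omega'$ likewise. Restriction is a bijection $\Omega'\to\Omega$ that preserves henselizations. The two quotients embed in the functions on $\Omega$ and $\Omega'$. So the map is injective.

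For surjectivity, compactify $V$ and let $\overline V'$ be the normalization of the compactification in $V'$. It contains $V'$ as an open subscheme. Write $c'\in G_j(V'-Z')$ as a combination of disjoint simplices in its support, each dominating a local ring of $\overline V'$. Then subdivide barycentrically. On each resulting simplex, the centres of the $v^1$ form a chain of specializations $x_1,\dots,x_j$ on $\overline V'$.

Simplices with $x_1\notin V'$ lie in $G_j(V')$, and we discard them. For the others $x_1\in Z'$. Since $Z'$ is proper over $V$, every $x_i$ lying over $V$ then lies in $Z'$. Hence the push-forward of the remaining chain belongs to $G_j(V-Z)$, and its values on $\Omega$ are those of $c'$ on $\Omega'$.
\end{proof}

\begin{lem}\label{stalks}
The Nisnevich stalk of $G_\bullet$ at a generic point $\Spec L$ is $C_\bullet(L,\nz)$. Its other stalks are zero.
\end{lem}

\begin{proof}
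A simplex lies at infinity for any open set on which its parameters are units. This gives the first assertion.

Let $x$ be a non-generic point of $V=\Spec B$, and let $c\in G_j(V)$ with $j\geq1$. For $v$ in the support of $c$, some $b\in B$ has $v^1(b)<0$. Multiplying a high power of $b$ by a nonzero function vanishing at $x$, we get $a\in B$ with $a(x)=0$ and $v(a)<0$. On a simplex around $v$, the element $a^{-1}$ is a unit times a monomial. Let $\delta$ be the greatest common divisor of its exponents.

Near $y=0$, the equation $y^{n\delta}+y=a$ defines a Nisnevich neighbourhood of $x$. Above the simplex, $y$ has value $v(a)/(n\delta)$, so all ramification indices are divisible by $n$. Finitely many such simplices cover the support of $c$. Hence $c$ restricts to zero on a common neighbourhood.

For $j=0$, shrink $V$ until some divisorial valuation is at infinity, and apply the same construction to that valuation. The neighbourhood obtained has degree divisible by $n$, so restriction kills $G_0(V)$.
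\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Place $G_j$ in cohomological degree $d-j$. By Lemma \ref{stalks} and Theorem \ref{seq}, the sheafification of $G_\bullet$ is a resolution of $\cH_X$. By Lemma \ref{excision}, $G_\bullet$ has the Mayer--Vietoris property for Nisnevich squares. It therefore computes its own hypercohomology \cite[Theorem 3.4]{CHSW}:
\begin{equation}\label{formula}
H^i_\Nis(V,\cH_X)=H_{d-i}(G_\bullet(V)).
\end{equation}

If $X$ is proper over $\Z$, every valuation has a centre on $X$. So $G_\bullet(X)$ is $\nz$ in degree zero, which proves (1).

In (2), the valuative criterion shows that the same valuations have a centre on $V$ and on $V\times_XX'$. The two schemes therefore have the same complex $G_\bullet$. By \eqref{formula} they have the same cohomology, compatibly in $V$.
\end{proof}

\section{\'Etale cohomology of singular schemes over finite fields}

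\begin{proof}[Proof of Theorem \ref{comp}]
For a henselian local ring $A$ of characteristic $p$ with residue field $\kappa$, the map
\[H^q_\et(A,\nz(d))\to H^q(\kappa,\nz(d))\]
is bijective for $q>d$. This is classical away from $p$. For the $p$-part it is the rigidity theorem \cite[Theorem 5.2]{AMMN}, which places the fibre of the map of complexes in degrees at most $d$.

Hence $R^q\epsilon_*\nz(d)=0$ for $q>d+1$. The sheaf $\mathcal R=R^{d+1}\epsilon_*\nz(d)$ has nonzero stalks only at points of dimension $d$. By the remark at the start of \S5, it is the direct sum of the direct images of the $\cH_Y$, where $Y$ runs over the reduced irreducible components of dimension $d$. For smooth $X$, this is the identification used in \eqref{gersten}.

By Theorem \ref{main}, $H^i_\Nis(X,\mathcal R)=0$ for $i<d$. The assertion now follows from the triangle
\[\tau_{\leq d}R\epsilon_*\nz(d)\to R\epsilon_*\nz(d)\to\mathcal R[-d-1].\qedhere\]
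\end{proof}

\end{document}
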